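\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cJ}{\mathcal{J}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diam}{diam}

\title{Packing ellipsoids and superballs with rotations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the supremum of the densities of packings of $\RR^n$ by congruent ellipsoids is $\Theta(n^{-1/2})$, and that for linear images of the $\ell_p$-ball with fixed $p>2$ it is $\Theta(n^{-1/p})$. Translative packings of the same bodies are exponentially sparse. We also show that the packing density of ellipsoids is bounded away from $1$, answering a question of Bezdek and Kuperberg, and that undistorted superballs have exponentially small packing density even when rotations are allowed.
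\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Equal balls can fill only an exponentially small part of a high-dimensional space. Kabatiansky and Levenshtein~\cite{KL78} bounded their density in $\RR^n$ by $2^{-(0.599\ldots+o(1))n}$, and the constant was recently raised to $0.604\ldots$~\cite{OAI}. The best constructions~\cite{Kla25,AGZ26,GGS26} exceed $2^{-n}$ by a polynomial factor. The unit $\ell_p$-balls $B_p^n:=\{x\in\RR^n:\norm{x}_p\le1\}$ behave similarly as long as only translations are used. For \emph{superballs}, meaning $p>2$, van der Corput and Schaake~\cite{CS36} bounded the translative density by $2^{-(1/p+o(1))n}$, and Sah, Sawhney, Stoner, and Zhao~\cite{SSSZ} improved the exponent for every $p$. These bounds hold equally for translates of any linear image of the body, such as an ellipsoid.

This paper determines how much is gained by allowing rotations. Throughout, $n\ge2$. The \emph{density} of an arrangement of bodies is the upper limit, as $L\to\infty$, of $(2L)^{-n}$ times the total volume of the bodies contained in $[-L,L]^n$. For a convex body $K\subset\RR^n$, let $\delta(K)$ be the supremum of the densities of packings by congruent copies of $K$, and let $\vartheta(K)$ be the infimum of the densities of coverings by congruent copies. Put
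\[
\delta^*(K):=\sup_{A\in GL_n(\RR)}\delta(AK),\qquad
\vartheta^*(K):=\inf_{A\in GL_n(\RR)}\vartheta(AK).
\]
Thus $\delta^*(B_2^n)$ is the best density achievable with congruent ellipsoids.

In the plane, congruent ellipses pack no better than disks~\cite{FT50}. Bezdek and Kuperberg~\cite{BK91} discovered that congruent ellipsoids in $\RR^3$ can pack better than balls. Further constructions were given by Wills~\cite{Wil91}, by Sch\"urmann~\cite{Sch02}, and by Donev, Stillinger, Chaikin, and Torquato~\cite{DSCT04}, who reached density $0.7707\ldots$ in $\RR^3$. We know of no earlier construction of density $2^{-o(n)}$, and of no earlier upper bound on $\delta^*(B_2^n)$ below $1$ for any $n\ge3$. Our main result closes this gap up to a constant factor.

\begin{theorem}\label{thm:main}
For every fixed $1<p<\infty$,
\[
\delta^*(B_p^n)=\Theta_p\bigl(n^{-1/\max\{p,2\}}\bigr).
\]
For ellipsoids, there is an absolute constant $C$ such that
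\[
(1+o(1))\sqrt{\frac{\pi}{2n}}=\frac{\vol B_2^n}{2\vol B_2^{n-1}}\le\delta^*(B_2^n)\le\frac{C}{\sqrt n}.
\]
\end{theorem}

\begin{remark}
For $n=24$ the lower bound is $0.253\ldots$, more than $130$ times the density of the Leech lattice packing. For a suitably stretched superball, rotations raise the optimal density from less than $2^{-n/p}$ to order $n^{-1/p}$.
\end{remark}

The construction works for every convex body, and also for coverings.

\begin{theorem}\label{thm:general}
Every convex body $K\subset\RR^n$ satisfies $\delta^*(K)\ge1/n$ and $\vartheta^*(K)<e$. If $K$ is centrally symmetric, then $\delta^*(K)\ge n^{-1/2}$.
\end{theorem}

By Theorem~\ref{thm:main}, the last bound is optimal up to a constant factor. For comparison with the covering bound, coverings by equal balls have density $\Omega(n)$~\cite{CFR59}.

Bezdek and Kuperberg~\cite[Section 8.2]{BK10} raised the possibility that ellipsoids of high aspect ratio pack $\RR^3$ with density arbitrarily close to $1$. This does not happen in any dimension.

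\begin{theorem}\label{thm:gap}
We have $\sup_{n\ge2}\delta^*(B_2^n)<1$. In dimension three, $\delta^*(B_2^3)\le1-10^{-18}$.
\end{theorem}

The linear maps in our construction are extremely ill-conditioned. The last theorem shows that distortion cannot be dispensed with: for superballs themselves, the exponential decay in \cite{CS36,SSSZ} survives rotations.

\begin{theorem}\label{thm:super}
There is an absolute constant $c>0$ such that for every $p\ge2$ we have $\delta(B_p^n)\le2^{-cn/p}$ for all sufficiently large $n$.
\end{theorem}

Earlier bounds on $\delta(B_p^n)$ are discussed in Section~\ref{sec:review}.

\section{Proof of main theorem}\label{sec:proof}

\subsection{Columns}
We write $|\cdot|$ for the Euclidean norm and $K|v^\perp$ for the orthogonal projection of $K$ onto $v^\perp$. For $v\ne0$ define
\[
\sh_K(v):=|v|\vol_{n-1}(K|v^\perp)=\vol(K+[0,v])-\vol K,
\qquad
\sigma(K):=\max_{v\in\partial(K-K)}\frac{\vol K}{\sh_K(v)}.
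\]
The second expression for $\sh_K$ shows that $\sigma$ is an affine invariant. If $v\in\partial(K-K)$, then the translates $K+\ZZ v$ form a packing of the column $K+\RR v$ with relative density $\vol K/\sh_K(v)$. We will show that $\delta^*(K)\ge\sigma(K)$ for every $K$, and that the reverse inequality holds up to a constant factor when $K$ is the unit ball of a uniformly convex norm.

Parallel columns of many different widths can nearly tile space.

\begin{lemma}\label{lem:vitali}
Let $S\subset\RR^{n-1}$ be a convex body and let $\epsilon,t_0>0$. There are a cube $Q$ and finitely many disjoint sets $y_i+t_iS\subset Q$, with all $t_i\ge t_0$, of total volume at least $(1-\epsilon)\vol Q$. There is also a cube $Q$ that is covered by finitely many sets $y_i+t_iS$, with all $t_i\ge t_0$, of total volume at most $(1+\epsilon)\vol Q$.
\end{lemma}

\begin{proof}
By Vitali's covering theorem, for any $\epsilon'>0$ the unit cube contains finitely many disjoint positive homothets of $S$ of total volume at least $1-\epsilon'$. The rest of the cube is Jordan measurable, so it is covered by finitely many small cubes of total volume at most $2\epsilon'$. Each small cube lies in a homothet of $S$ whose volume is larger by a factor depending only on $S$. Take $\epsilon'$ small, and then dilate the whole configuration until all ratios are at least $t_0$.
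\end{proof}

\subsection{Rotations that act as shears}
Bezdek and Kuperberg~\cite{BK91} had the idea of inserting thin columns into the gaps of a packing and then applying one linear map that makes all the bodies congruent. We need to do this for arbitrarily many column widths at once, and for an arbitrary body.

Let $Nx:=(x_2,\dots,x_n,0)$, and for $t>0$ put
\[
T_t:=I+tN,\qquad W_t:=I+t^{-1}N^{\mathsf T},\qquad Z_t:=T_tW_t^{-1}.
\]
All three matrices have determinant $1$. For $i<n$ we have $(T_tx)_i=x_i+tx_{i+1}=t(W_tx)_{i+1}$, and hence $(Z_tx)_i=tx_{i+1}$. Therefore
\begin{equation}\label{eq:column}
Z_t(\RR\times S)=(tS)\times\RR\qquad\text{for all }S\subset\RR^{n-1}.
\end{equation}
So $Z_t$ widens a column by the factor $t$ while preserving volume.

\begin{lemma}\label{lem:shear}
Let $K$ be a convex body with $0$ in its interior, and let $\epsilon>0$. There is $t_0>0$ such that for any $t_1,\dots,t_r\ge t_0$ there are $A\in GL_n(\RR)$ and $U_1,\dots,U_r\in SO(n)$ with
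\[
(1+\epsilon)^{-1}U_iAK\subset AZ_{t_i}K\subset(1+\epsilon)U_iAK\qquad(1\le i\le r).
\]
\end{lemma}

\begin{proof}
Let $\mathcal U$ be an open neighborhood of $I$ such that $(1+\epsilon)^{-1}WK\subset K\subset(1+\epsilon)WK$ for all $W\in\mathcal U$. Choose $t_0$ so that $W_t\in\mathcal U$ for all $t\ge t_0$.

Write $T_{t_i}=\exp X_i$ with $X_i$ strictly upper triangular. Let $A=\operatorname{diag}(\lambda,\lambda^2,\dots,\lambda^n)$ and
\[
U_i:=\exp\bigl(AX_iA^{-1}-(AX_iA^{-1})^{\mathsf T}\bigr)\in SO(n).
\]
Then $A^{-1}U_iA=\exp(X_i-A^{-2}X_i^{\mathsf T}A^2)$. The $(k,l)$ entry of $A^{-2}X_i^{\mathsf T}A^2$ is $\lambda^{2(l-k)}(X_i)_{lk}$, and this vanishes unless $l<k$. Hence $A^{-1}U_iA\to T_{t_i}$ as $\lambda\to\infty$, and so $Z_{t_i}^{-1}A^{-1}U_iA\to W_{t_i}$. For large $\lambda$, all $r$ matrices $W=Z_{t_i}^{-1}A^{-1}U_iA$ therefore lie in $\mathcal U$. Apply $AZ_{t_i}$ to the corresponding inclusions.
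\end{proof}

\begin{proposition}\label{prop:construction}
Let $K\subset\RR^n$ and $S\subset\RR^{n-1}$ be convex bodies, let $h>0$, and put $\tau=\vol K/(h\vol S)$.
\begin{enumerate}
\item[(a)] If the translates $K+h\ZZ e_1$ form a packing contained in $\RR\times S$, then $\delta^*(K)\ge\tau$.
\item[(b)] If they cover $\RR\times S$, then $\vartheta^*(K)\le\tau$.
\end{enumerate}
In particular, $\delta^*(K)\ge\sigma(K)$ for every convex body $K$.
\end{proposition}

\begin{proof}
Translating $K$ and $S$, we may assume that $0$ is interior to $K$. Fix $\epsilon>0$, take $t_0$ from Lemma~\ref{lem:shear}, and take the packing or covering $\{y_i+t_iS\}$ of a cube $Q$ from Lemma~\ref{lem:vitali}. By \eqref{eq:column}, a translate of the arrangement $Z_{t_i}(K+h\ZZ e_1)$ packs or covers the column $(y_i+t_iS)\times\RR$ with relative density $\tau$. Repeat these columns along a lattice tiling of $\RR^{n-1}$ by $Q$. In case (a) we obtain a packing of $\RR^n$ of density at least $(1-\epsilon)\tau$, and in case (b) a covering of density at most $(1+\epsilon)\tau$.

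Now apply the map $A$ of Lemma~\ref{lem:shear}. The arrangement is a finite union of lattice arrangements, so its density does not change. Replace each translate of $AZ_{t_i}K$ by the corresponding translate of $(1+\epsilon)^{-1}U_iAK$ in case (a), and of $(1+\epsilon)U_iAK$ in case (b). The result is a packing or covering by congruent copies of a single linear image of $K$, and the density has been multiplied by $(1+\epsilon)^{-n}$ or $(1+\epsilon)^n$, respectively. Let $\epsilon\to0$.

For the last assertion, apply a linear map so that the maximum defining $\sigma(K)$ is attained at $v=e_1$. Then use (a) with $h=1$ and $S=K|e_1^\perp$.
\end{proof}

\subsection{Thickening}\label{sec:thick}
We turn to upper bounds. As in Blichfeldt's method~\cite{Bli29,FK93}, we enlarge the bodies of a packing and control their overlaps; see \cite{AAB26} for a thickening argument in a different packing problem. Here the estimates must not depend on the eccentricity of the body. We achieve this by thickening all bodies along one common segment and bounding the second moment of the multiplicity by induction on the length of that segment.

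Let $K=-K$ be a convex body with norm $\norm{\cdot}_K$. For $c>0$ define
\[
\omega(c):=\sup\{\norm{x-y}_K: x,y\in K,\ \norm{(x+y)/2}_K\ge1-c\},\qquad d(c):=\omega(2c)+2c.
\]
These functions do not change when $K$ is replaced by a linear image. Clarkson's inequalities~\cite{Cla36} give $\norm{(x+y)/2}_p^q+\norm{(x-y)/2}_p^q\le1$ for $x,y\in B_p^n$, where $q=\max\{p,p/(p-1)\}$. Thus
\begin{equation}\label{eq:clarkson}
\omega(c)\le2(qc)^{1/q}\qquad\text{for }K=B_p^n,\ 1<p<\infty.
\end{equation}

Consider a packing by bodies $K_j=a_j+U_jK$ with $U_j\in O(n)$, and write $\norm{x}_j:=\norm{U_j^{-1}x}_K$.

\begin{lemma}\label{lem:cap}
Let $j\ne k$, and let $E$ be a set on which $\norm{\cdot}_j$ and $\norm{\cdot}_k$ are at most $c$. Then $(K_j+E)\cap(K_k+E)$ has diameter at most $d(c)$ in each of these two norms.
\end{lemma}

\begin{proof}
Choose a nonconstant affine function $\phi$ with $\phi\le0$ on $K_j$ and $\phi\ge0$ on $K_k$. Scale it so that its linear part $\psi$ has maximum $1$ on $U_jK$. Then $\phi(a_j)\le-1$. A point of the intersection can be written as $a_j+x+u=y+u'$ with $\norm{x}_j\le1$, $y\in K_k$, and $u,u'\in E$. We have
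\[
\psi(x)=\phi(y)-\phi(a_j)+\psi(u')-\psi(u)\ge1-2c.
\]
If $x$ and $x'$ arise from two such points, then $\norm{(x+x')/2}_j\ge1-2c$, so $\norm{x-x'}_j\le\omega(2c)$. The two points are therefore within $d(c)$ of each other in $\norm{\cdot}_j$. The claim for $\norm{\cdot}_k$ follows by symmetry.
\end{proof}

Given a vector $v$, define
\[
K_j(R,c):=a_j+RU_jK+[-cv,cv].
\]

\begin{lemma}\label{lem:thick}
Suppose that $c_0>0$ satisfies
\begin{equation}\label{eq:dini}
\sum_{i\ge0}d(2^{-i}c_0)\le\frac1{14}.
\end{equation}
Let $\cJ$ be a finite set of indices, and let $\Omega$ be a cube, such that $\norm{v}_j\le1$ and $K_j(1,c_0)\subset\Omega$ for all $j\in\cJ$. Then
\[
D:=\sum_{j\in\cJ}\vol K_j(1,c_0)\le8\vol\Omega.
\]
\end{lemma}

\begin{proof}
For $0<R\le1$ and $0<c\le c_0$, let $M_{R,c}$ be the sum of the indicator functions of the sets $K_j(R,c)$, $j\in\cJ$. Summing over ordered pairs in $\cJ$, put
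\[
V(R,c):=\sum_{j\ne k}\vol\bigl(K_j(R,c)\cap K_k(R,c)\bigr),
\]
so that $V(R,c)\le\int M_{R,c}^2\le V(R,c)+D$. Splitting $[-cv,cv]$ into two halves gives
\[
M_{R,c}(z)\le M_{R,c/2}(z+cv/2)+M_{R,c/2}(z-cv/2).
\]
Taking $L^2$ norms, we obtain
\begin{equation}\label{eq:double}
V(R,c)\le4\bigl(V(R,c/2)+D\bigr).
\end{equation}

Let $c_i=2^{-i}c_0$ and $R_i=1-\frac7n\sum_{l\ge i}d(c_l)$. Suppose that $j\ne k$ and that the convex set $P=K_j(R_i,c_i)\cap K_k(R_i,c_i)$ contains a point $z_0$. Since $R_{i+1}=R_i+\frac7nd(c_i)$, Lemma~\ref{lem:cap} gives
\[
P+\tfrac7n(P-z_0)\subset K_j(R_{i+1},c_i)\cap K_k(R_{i+1},c_i).
\]
The left side has volume $(1+7/n)^n\vol P\ge8\vol P$. Summing over pairs and applying \eqref{eq:double}, we get
\[
V(R_i,c_i)\le\tfrac18V(R_{i+1},c_i)\le\tfrac12\bigl(V(R_{i+1},c_{i+1})+D\bigr).
\]
All the values $V(R_i,c_i)$ are at most $|\cJ|D$, so iterating yields $V(R_0,c_0)\le D$. Hence $\int M_{R_0,c_0}^2\le2D$.

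By \eqref{eq:dini} we have $R_0\ge1-1/(2n)$, so $\int M_{R_0,c_0}\ge R_0^nD\ge D/2$. The Cauchy--Schwarz inequality now gives $D^2/4\le2D\vol\Omega$.
\end{proof}

Congruence enters only through the choice of $v$. Let $v$ be a positive multiple of a standard Gaussian vector. Then every $\norm{v}_j$ has the same distribution as $\norm{v}_K$, and
\begin{equation}\label{eq:moment}
\EE\norm{v}_K^2\le3(\EE\norm{v}_K)^2.
\end{equation}
To verify this, take $v$ standard and let $b$ be the Euclidean Lipschitz constant of $\norm{\cdot}_K$. The Gaussian Poincar\'e inequality bounds the variance of $\norm{v}_K$ by $b^2$. Also $\norm{\cdot}_K\ge|\langle\cdot,u\rangle|$ for some $u$ with $|u|=b$, so $\EE\norm{v}_K\ge b\sqrt{2/\pi}$. Finally, $1+\pi/2<3$.

\begin{proposition}\label{prop:upper}
If $K=-K$ and $c_0$ satisfies \eqref{eq:dini}, then $\delta^*(K)\le96\,\sigma(K)/c_0$.
\end{proposition}

\begin{proof}
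By linear invariance of $d$ and $\sigma$, it suffices to bound $\delta(K)$. Suppose that $r$ bodies of a packing lie in $[-L,L]^n$. Scale the Gaussian vector so that $\EE\norm{v}_K=1/6$. By \eqref{eq:moment},
\[
\EE\bigl[\norm{v}_K\,;\,\norm{v}_K\le1\bigr]\ge\EE\norm{v}_K-\EE\norm{v}_K^2\ge\tfrac1{12}.
\]
We can therefore fix $v\ne0$ with $\sum_{j\in\cJ}\norm{v}_j\ge r/12$, where $\cJ$ indexes those of the $r$ bodies for which $\norm{v}_j\le1$. Since $2v/\norm{v}_j\in\partial(K_j-K_j)$,
\[
\vol K_j(1,c_0)\ge\sh_{K_j}(2c_0v)\ge c_0\norm{v}_j\frac{\vol K}{\sigma(K)}.
\]
As $c_0<1$, the sets $K_j(1,c_0)$ with $j\in\cJ$ lie in a cube of side $2L+2\diam K$. Lemma~\ref{lem:thick} gives
\[
\frac{c_0\,r\vol K}{12\,\sigma(K)}\le8(2L+2\diam K)^n.
\]
Divide by $(2L)^n$ and let $L\to\infty$.
\end{proof}

\subsection{Shadows of $\ell_p$-balls}
The remaining computation uses a projection formula of Barthe and Naor~\cite{BN02}, whose short derivation we include.

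\begin{lemma}\label{lem:sigma}
For fixed $1<p<\infty$, we have $\sigma(B_p^n)=\Theta_p(n^{-1/\max\{p,2\}})$.
\end{lemma}

\begin{proof}
Let $K=B_p^n$ and $f(x)=\exp(-\norm{x}_p^p)$, so that $\int f=\Gamma(1+n/p)\vol K$. The function $f$ is unimodal on each line, and $y\mapsto\min_s\norm{y+sv}_p$ is the norm on $v^\perp$ with unit ball $K|v^\perp$. Hence
\[
\int|\langle\nabla f,v\rangle|=2|v|\int_{v^\perp}\max_sf(y+sv)\,dy=2\,\Gamma\Bigl(1+\frac{n-1}p\Bigr)\sh_K(v).
\]
Let $X_1,\dots,X_n$ be independent with density proportional to $e^{-|t|^p}$, and let $\xi_i=p\sgn(X_i)|X_i|^{p-1}$. Dividing by $\int f$ gives
\[
\frac{\sh_K(v)}{\vol K}=\frac{\Gamma(1+n/p)}{2\,\Gamma(1+(n-1)/p)}\,\EE\Bigl|\sum_iv_i\xi_i\Bigr|.
\]
The sum has second moment $|v|^2\EE\xi_1^2$ and fourth moment at most $3|v|^4\EE\xi_1^4$. By H\"older's inequality, its first absolute moment is $\Theta_p(|v|)$. The ratio of gamma functions is $\Theta_p(n^{1/p})$. The minimum of $|v|$ subject to $\norm{v}_p=2$ is $2\min\{1,n^{1/2-1/p}\}$, and the lemma follows.
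\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By \eqref{eq:clarkson}, condition \eqref{eq:dini} holds for $B_p^n$ with some $c_0$ depending only on $p$. Propositions~\ref{prop:construction} and~\ref{prop:upper} give
\[
\sigma(B_p^n)\le\delta^*(B_p^n)\le96\,\sigma(B_p^n)/c_0.
\]
Now apply Lemma~\ref{lem:sigma}. For $p=2$ we have $\sigma(B_2^n)=\vol B_2^n/(2\vol B_2^{n-1})$, and Stirling's formula gives the stated asymptotics.
\end{proof}

\section{Proofs of the remaining theorems}\label{sec:rest}

\subsection{General convex bodies}
We need a standard comparison of a convex body with cylinders.

\begin{lemma}\label{lem:cylinder}
Let $K\subset\RR^n$ be a convex body.
\begin{enumerate}
\item[(a)] For all $v\in\partial(K-K)$, we have $\vol K\le\sh_K(v)\le n\vol K$.
\item[(b)] There are $h>0$ and a convex body $S\subset\RR^{n-1}$ such that $K+h\ZZ e_1$ covers $\RR\times S$ and $\vol K\le\bigl(\frac n{n-1}\bigr)^{n-1}h\vol S$.
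\end{enumerate}
\end{lemma}

\begin{proof}
Let $H$ be the length of a longest chord of $K$ parallel to $e_1$. For $0\le s\le H$, let $S_s$ be the set of points of $K|e_1^\perp$ over which the chord has length at least $s$. The chord length is a concave function, so $S_s$ is convex, and $\phi(s):=(\vol S_s)^{1/(n-1)}$ is concave by the Brunn--Minkowski inequality. It is also continuous and nonincreasing, and $\vol K=\int_0^H\phi^{n-1}$.

For (a), rotate so that $v=He_1$. Then $\sh_K(v)=H\phi(0)^{n-1}$, and the claim follows from $(1-s/H)\phi(0)\le\phi(s)\le\phi(0)$.

For (b), let $h$ maximize $s\phi(s)^{n-1}$ and put $S=S_h$. Then $K+h\ZZ e_1$ covers $\RR\times S$. The concave function $\phi$ lies below the smooth convex function $\phi(h)(h/s)^{1/(n-1)}$ and touches it at $s=h$. A line separating the region below the first graph from the region above the second must be the tangent to the second at $h$. Hence $\phi(s)\le\phi(h)(n-s/h)/(n-1)$, and
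\[
\vol K\le\vol S\int_0^{nh}\Bigl(\frac{n-s/h}{n-1}\Bigr)^{n-1}ds=\Bigl(\frac n{n-1}\Bigr)^{n-1}h\vol S.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
The first two assertions follow from Proposition~\ref{prop:construction} and Lemma~\ref{lem:cylinder}. Suppose that $K=-K$. By a theorem of Petty~\cite{Pet61}, after a linear map the surface area measure $\mu$ of $K$ is isotropic: $\int\langle u,\xi\rangle^2\,d\mu(\xi)=|\mu|/n$ for every unit vector $u$, where $|\mu|$ is the total mass. Let $ru$, with $r>0$ and $|u|=1$, be a point of $\partial K$ nearest to $0$. The support function of $K$ is at least $r$ on unit vectors, so $\vol K\ge r|\mu|/n$. Cauchy's projection formula and the Cauchy--Schwarz inequality give
\[
\sh_K(2ru)=r\int|\langle u,\xi\rangle|\,d\mu(\xi)\le\frac{r|\mu|}{\sqrt n}.
\]
Thus $\delta^*(K)\ge\sigma(K)\ge n^{-1/2}$.
\end{proof}

\subsection{Fixed dimension}
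Proposition~\ref{prop:upper} says nothing in small dimensions, so we use Lemma~\ref{lem:cap} differently. In a nearly perfect packing, most consecutive chords on a line almost touch. We show that this would force too many bodies to crowd around a single chord. The notation is that of Section~\ref{sec:thick}.

\begin{proposition}\label{prop:gap}
Let $K=-K\subset\RR^n$, and put $\alpha=1/(32n)$ and $\beta=1/(4n)$. Suppose that $0<c\le1$ and that $\lambda:=\beta/(2d(c))$ satisfies $\lambda^{n-1}\ge256n/(\alpha^3\beta)$. Then $\delta^*(K)\le1-c\alpha/64$.
\end{proposition}

\begin{proof}
Again it suffices to bound $\delta(K)$. Suppose that a packing has density greater than $1-\epsilon$, where $0<\epsilon\le1/2$. We must show that $\epsilon\ge c\alpha/64$. Choose a large cube $\Omega$ such that the bodies inside it have total volume at least $(1-\epsilon)\vol\Omega$, and such that the $(\diam K)$-neighborhood $\Omega'$ of $\Omega$ has volume at most $(1+\epsilon)\vol\Omega$. Discard all other bodies.

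Given $v\ne0$, consider the lines parallel to $v$. Measure length along them in units of $v$, and measure sets of lines by $|v|$ times Lebesgue measure on $v^\perp$. Then volume is the integral of length, and the lines meeting $K_j$ have measure $s_j:=\sh_{K_j}(v)$. By Lemma~\ref{lem:cylinder}(a),
\begin{equation}\label{eq:sj}
\tfrac12\norm{v}_j\vol K\le s_j\le\tfrac n2\norm{v}_j\vol K.
\end{equation}
A \emph{chord} is a set $\ell\cap K_j$, where $\ell$ is such a line meeting the interior of $K_j$. The measure of a set of chords is the integral over $\ell$ of the number of its members on $\ell$. Call $j$ \emph{good} if $\alpha^2\le\norm{v}_j\le1$. Call a chord of $K_j$ \emph{good} if $j$ is good and the chord meets $K_j(1-\beta,0)$. All other indices and chords are \emph{bad}.

Let $\mathsf g$ and $\mathsf b$ be the measures of the good and bad chords. Since $1-(1-\beta)^{n-1}\le1/4$, we have $\mathsf b\le\frac14\sum_js_j+\sum_{j\text{ bad}}s_j$. Together with \eqref{eq:sj}, this gives
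\[
\mathsf g-\mathsf b\ge\Bigl(\frac14\sum_j\norm{v}_j-n\sum_{j\text{ bad}}\norm{v}_j\Bigr)\vol K.
\]
Take $v$ Gaussian with $\EE\norm{v}_K=\alpha$. By \eqref{eq:moment}, $\EE[\norm{v}_j\,;\,j\text{ bad}]\le4\alpha^2$. As $\alpha/4-4n\alpha^2=\alpha/8$, we can fix $v$ with $\mathsf g-\mathsf b\ge\frac\alpha{16}\vol\Omega$.

Order the chords on each line in the direction of $v$. The good chords followed by an empty interval of length $c$ have measure at most $(2\epsilon/c)\vol\Omega$, because these intervals are disjoint and, up to a null set, lie in the uncovered part of $\Omega'$. The good chords whose successor is bad have measure at most $\mathsf b$. Every other good chord is followed within distance $c$ by a good chord. For distinct good $j,k$, let $P_{jk}$ be the set of lines meeting each of the three sets
\[
K_j(1-\beta,0),\qquad K_k(1-\beta,0),\qquad K_j(1,c)\cap K_k(1,c).
\]
We have shown that
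\begin{equation}\label{eq:many}
\sum_{j\ne k}\operatorname{meas}P_{jk}\ge\Bigl(\frac\alpha{16}-\frac{2\epsilon}c\Bigr)\vol\Omega.
\end{equation}

If $P_{jk}$ is nonempty, fix $\ell_0\in P_{jk}$ and points $x_j,x_k,z_0\in\ell_0$ in the three respective sets. We have $\norm{x_j-z_0}_j\le3$ and $\norm{x_k-z_0}_k\le3$, so $x_j$ and $x_k$ are at distance at most $6/\alpha^2$ along $\ell_0$. Let $P'_{jk}$ be the dilate of $P_{jk}$ about $\ell_0$ by the factor $\lambda$. Each line in $P'_{jk}$ has the form $\ell_0+u$, where $u=\lambda(z-z_0)$ and $z\in K_j(1,c)\cap K_k(1,c)$. Lemma~\ref{lem:cap} gives $\norm{u}_j,\norm{u}_k\le\beta/2$. So this line contains the point $x_j+u$ of $K_j$, and its open interval of length $\beta$ centered at $x_k+u$ lies in the interior of $K_k$.

Fix a good $j$ and a line $\ell$. The intervals just found, for the various $k$ with $\ell\in P'_{jk}$, are disjoint. Their centers lie within $6/\alpha^2$ of $\ell\cap K_j$, which has length at most $2/\alpha^2$. Hence there are at most $15/(\alpha^2\beta)$ such $k$, and there are none unless $\ell$ meets $K_j$. By \eqref{eq:sj},
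\[
\lambda^{n-1}\sum_{j\ne k}\operatorname{meas}P_{jk}\le\frac{15}{\alpha^2\beta}\sum_{j\text{ good}}s_j\le\frac{8n}{\alpha^2\beta}\vol\Omega.
\]
Comparing with \eqref{eq:many} gives $\alpha/16-2\epsilon/c\le\alpha/32$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
For $K=B_2^n$, \eqref{eq:clarkson} gives $d(c)\le4\sqrt c+2c$. So Proposition~\ref{prop:gap} shows that $\delta^*(B_2^n)<1$ for each $n$, while $\delta^*(B_2^n)\to0$ by Theorem~\ref{thm:main}. For $n=3$, take $c=10^{-14}$. Then $\lambda^2>10^{10}>256\cdot3\cdot96^3\cdot12$, and $c\alpha/64>10^{-18}$.
\end{proof}

\begin{remark}
Proposition~\ref{prop:gap} gives $\delta^*(K)<1$ for every strictly convex $K=-K$, since then $d(c)\to0$ as $c\to0$. By contrast, Proposition~\ref{prop:construction} gives $\delta^*(K)=1$ for every cylinder $K$ over a convex base.
\end{remark}

\subsection{Undistorted superballs}
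Fix $p\ge2$ and a sufficiently small absolute constant $\eta>0$. Throughout this subsection $n$ is sufficiently large in terms of $p$ and $\eta$. Put
\[
m:=n/p,\qquad\Lambda:=\eta^{-1/4},\qquad F(x):=\norm{x}_p^p,\qquad g(x):=\nabla F(x)/p=\bigl(\sgn(x_i)|x_i|^{p-1}\bigr)_{i}.
\]
We pack copies of $K=\{F\le m\}$ and replace each one by the corresponding copy of
\[
G:=\bigl\{x:F(x)\le(1+\eta)m,\ \max_i|x_i|^p\le\Lambda,\ |g(x)|^2\ge m/2\bigr\}.
\]
This gains a factor $e^{\Omega(\eta m)}$ in volume, and we will see that it creates multiplicity only $e^{O(\eta^2m)}$.

\begin{lemma}\label{lem:volG}
We have $\vol G\ge e^{\eta m/2}\vol K$.
\end{lemma}

\begin{proof}
Let $X$ have density $e^{-|t|^p}/Z$, where $Z=2\Gamma(1+1/p)$. Note that $\vol K=Z^nm^m/\Gamma(1+m)\le Z^ne^m$. The variable $Y=|X|^p$ has density $y^{1/p-1}e^{-y}/\Gamma(1/p)$. Since $0.88\le\Gamma\le1$ on $[1,2]$, this density is at most $(2/p)e^{-y}$ for $y\ge1$, and
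\[
\EE Y=\frac1p,\qquad\EE|X|^{2p-2}=\frac{\Gamma(2-1/p)}{\Gamma(1/p)}\ge\frac{0.88}p,\qquad\EE[Y^2\,;\,Y>\Lambda/2]\le\frac{\eta^2}p.
\]
Let $X'$ be $X$ conditioned on $Y\le\Lambda/2$, an event of probability at least $1-\eta^2/p$. Then $(1-\eta^2)/p\le\EE|X'|^p<1/p$ and $\EE|X'|^{2p-2}>1/(2p)$. By the law of large numbers, a vector of $n$ independent copies of $X'$ lies with probability at least $1/2$ in
\[
G_0:=\bigl\{x:(1-2\eta^2)m\le F(x)\le m,\ \max_i|x_i|^p\le\Lambda/2,\ |g(x)|^2\ge m/2\bigr\}.
\]
Its density on $G_0$ is at most $Z^{-n}(1-\eta^2/p)^{-n}e^{-(1-2\eta^2)m}\le e^{4\eta^2m}/\vol K$. Since $G\supset(1+\eta)^{1/p}G_0$, we get $\vol G\ge\frac12(1+\eta)^me^{-4\eta^2m}\vol K$, which suffices.
\end{proof}

Let $\nu$ be the standard Gaussian measure on $\RR^n$, and put $\rho:=e^{-16\eta^2m}$.

\begin{lemma}\label{lem:moves}
For each $x\in G$ there is a closed convex set $C_x$ with $\nu(C_x)\ge\rho$ such that
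\[
F(x+w/p)\le(1-\eta)m+\tfrac12\eta^{-1/2}|w|^2\qquad\text{for all }w\in C_x.
\]
\end{lemma}

\begin{proof}
Write $g=g(x)$, $b=\ln\Lambda$, and $r_i=b+p(1-|x_i|)_+$. Define
\[
w^0:=-\frac{3\eta m}{|g|^2}\,g,\qquad
C:=\{u:|\langle g,u\rangle|\le\eta m,\ |u_i|\le r_i\text{ for all }i\},\qquad C_x:=w^0+C.
\]
The coordinate $w^0_i$ has sign opposite to $x_i$, and $|w^0_i|\le6\eta\Lambda|x_i|\le|x_i|$. So for $w\in C_x$,
\[
|x_i+w_i/p|\le|x_i|+r_i/p=\max\{1,|x_i|\}+b/p\le\Lambda^{1/p}(1+b/p)\le\Lambda^{2/p}.
\]
Hence the Hessian of $F$ is at most $p^2\Lambda^2I$ on the segment from $x$ to $x+w/p$. Since $\langle g,w\rangle\le-2\eta m$, Taylor's theorem gives the claimed inequality.

It remains to estimate $\nu(C_x)$. As $|g|^2\le\Lambda F(x)\le2\Lambda m$, the slab $\{|\langle g,u\rangle|\le\eta m\}$ has measure at least $1/2$. Also
\[
\nu\{|u_i|>r_i\}\le e^{-r_i^2/2}\le e^{-b^2/2}e^{-p(1-|x_i|)_+}\le\eta^2e^{-p(1-|x_i|)_+}.
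\]
For $0\le s\le1$ we have $(1-s)^pe^{ps}\ge(1-s^2)^p\ge1-ps^2$, and so
\[
e^{-ps}\le(1-s)^p+ps^2e^{-ps}\le(1-s)^p+1/p.
\]
Therefore $\sum_ie^{-p(1-|x_i|)_+}\le F(x)+m\le3m$. By \v{S}id\'ak's inequality~\cite{Sid67}, the Gaussian measure of an intersection of origin-symmetric slabs is at least the product of their measures. Using $1-y\ge e^{-2y}$ for $0\le y\le1/2$, we get $\nu(C)\ge\frac12e^{-6\eta^2m}$. Finally, $C=-C$ and $|w^0|^2\le18\eta^2m$, so
\[
\nu(C_x)=e^{-|w^0|^2/2}\int_C\cosh\langle w^0,u\rangle\,d\nu(u)\ge\tfrac12e^{-15\eta^2m}\ge\rho.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:super}]
Let $\{a_j+U_jK\}$ be a packing. We claim that every point $z$ lies in fewer than $2/\rho$ of the sets $a_j+U_jG$. Suppose that it lies in $r\ge2/\rho$ of them. For these indices put $x_j=U_j^{-1}(z-a_j)\in G$ and $C_j=U_jC_{x_j}$. By rotation invariance, $s:=\sum_j\nu(C_j)\ge r\rho\ge2$. The Cauchy--Schwarz inequality gives
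\[
\sum_{j\ne k}\nu(C_j\cap C_k)\ge s^2-s\ge s^2/2,
\]
so $\nu(C_j\cap C_k)\ge\rho^2/2$ for some $j\ne k$.

Let $w$ be the point of $C_j\cap C_k$ nearest to $0$. If $w\ne0$, this convex set lies in a half-space of measure at most $\frac12e^{-|w|^2/2}$. So in all cases $|w|^2\le4\ln(1/\rho)=64\eta^2m$. Lemma~\ref{lem:moves} gives
\[
F(x_j+U_j^{-1}w/p)\le(1-\eta+32\eta^{3/2})m<m,
\]
and likewise for $k$. Thus $z+w/p$ is interior to two bodies of the packing. This contradiction proves the claim.

Integrating the claim over large cubes and applying Lemma~\ref{lem:volG}, we obtain
\[
\delta(B_p^n)\le\frac2\rho\cdot\frac{\vol K}{\vol G}\le2e^{16\eta^2m-\eta m/2}\le e^{-\eta n/(4p)}.\qedhere
\]
\end{proof}

\section{Remarks}\label{sec:remarks}

\subsection{Asymptotics}
Taking $h=2/\sqrt n$ and $S=\sqrt{1-1/n}\,B_2^{n-1}$ in Proposition~\ref{prop:construction}(b) gives
\[
\vartheta^*(B_2^n)\le\sqrt{\pi e/2}+o(1)=2.066\ldots+o(1).
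\]
We do not determine the leading constant in Theorem~\ref{thm:main}. It is natural to ask whether columns are asymptotically optimal, that is, whether $\delta^*(B_2^n)=(1+o(1))\sqrt{\pi/(2n)}$. Our upper bound needs uniform convexity, so it also leaves open the order of $\delta^*(B_1^n)$.

\subsection{Review of other bounds}\label{sec:review}
For coverings by translates, Rogers~\cite{Rog57} obtained density $(1+o(1))n\ln n$ for every convex body, and this order is now known to be necessary for some bodies~\cite{OAIcover}. Fejes T\'oth and Kuperberg~\cite{FK95} showed that congruent copies of an affine image of a strictly convex body can cover more thinly than any lattice arrangement. Theorem~\ref{thm:general} shows that the gain is unbounded as $n$ grows.

\medskip

For $p>2$, we know of no earlier exponential upper bound on $\delta(B_p^n)$. Comparison with the inscribed ball gives nothing in high dimensions, because the volume ratio is superexponential. The constant $c$ in Theorem~\ref{thm:super} is very small, and the theorem does not improve the bound of \cite{SSSZ} for translates. The lattice packings of Elkies, Odlyzko, and Rush~\cite{EOR91} show that the exponent $c/p$ has the right order as $p\to\infty$, up to a factor $O(\log\log p)$.

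\medskip

For $p=1$, exponential decay of $\delta(B_p^n)$ was proved by Fejes T\'oth, Fodor, and V\'igh~\cite{FFV15}. For $1<p<2$ it follows from Lemma~\ref{lem:cap}. The body $K=n^{1/p}B_p^n$ contains $\sqrt n\,B_2^n$. The mean of $|x|^2$ over $K$ is $O(n)$, so $K'=K\cap b\sqrt n\,B_2^n$ has at least half the volume of $K$ for some constant $b$. Given a packing by copies of $K$ and $0<c\le1$, consider the sets $a_j+(1+c)U_jK'$. Each meets at most $(4b+1)^n$ others, because the inscribed balls of the $K_j$ do not overlap. By Lemma~\ref{lem:cap} with $E=bc\sqrt n\,B_2^n$, each pairwise intersection has volume at most $d(bc)^n\vol K$. Choose $c=c(p)$ with $(4b+1)d(bc)\le1/2$. Then the part of each set that lies in no other has volume at least $\frac14(1+c)^n\vol K$, and so $\delta(B_p^n)\le4(1+c)^{-n}$. Thus $\delta(B_p^n)$ decays exponentially for every fixed $1\le p<\infty$.

\end{document}
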